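# Multiline queues for Koornwinder polynomials and the multispecies open ASEP

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a multiline queue formula, with fully factorized weights, for the symmetric, nonsymmetric and relative Koornwinder polynomials of every shape, with all six parameters. It specializes to a formula for the stationary distribution of the open-boundary exclusion process with any number of species and all five rates. In an explicit range of rates, this distribution is obtained by feeding independent two-species objects through a random queue.

## 1. Introduction

On a ring, the stationary distribution of the multispecies asymmetric simple exclusion process (ASEP) is given by the multiline queues of Ferrari–Martin [FM] and Martin [Mar]. These are stacks of rank-one objects, one for each column of a partition λ. With extra weights they give the Macdonald polynomials [CdGW, CMW2].

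With open boundaries the corresponding polynomials are Koornwinder's, and the partition function again factors over the columns of λ [Can, CGdGW]. The problem is to find a stacking rule that explains this and gives the individual probabilities and polynomials. It is discussed in [CMW3, §4], stated in [MV, §1], and called wide open in [C+]. The best previous results are as follows.

- For **one column**, Corteel, Mandelshtam and Williams solved the problem with rhombic staircase tableaux [CMW1, CMW3].
- For **arbitrary λ at the single point** $t=\gamma=\delta=0$, $\alpha=\beta=1$, Mandelshtam and Valencia-Porras obtained the stationary distribution from type C crystals [MV].
- For **arbitrary shapes and parameters** there are alcove walk formulas [RY, OS], compressed by Colmenarejo, Gagnon and Ram [CGR]. The compressed weights are themselves sums, and the shape $(2^n)$ has at least $2^{n(n+1)/2}$ terms. The relation to rhombic staircase tableaux is left open in [CGR].

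There is also a matrix product for $\lambda=(m^n)$ [FV], and a construction for a different, half-line model [BT].

We give a stacking rule for every λ and all parameters. Theorem 1 treats the symmetric and open ASEP polynomials, Theorem 2 the stationary distribution, and Theorem 3 all the relative polynomials $E^z_\mu$ of [CGR]. For bounded $\lambda_1$ the formulas have $n^{O(n)}$ terms.

The formulas are identities for general parameters. We prove that the ASEP weights are nonnegative only in the range (P) below. Outside it, individual terms can be negative.

Our row weights use the matrix ansatz algebra of [DEHP, Uch], in a two-layer form like that of [LP]. Our carriers are a reflecting version of the queues of [FM, Mar]. The main new ingredients are an order-independence property of carriers (Lemma 6) and the column recursion (7).

## 2. Definitions and results

We write $[S]=1$ if the statement $S$ holds, and $[S]=0$ otherwise.

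### 2.1 The polynomials

Let $\mathbb K=\mathbb Q(q,t,u,v,A,B)$. In terms of the Askey–Wilson parameters,
$$u=-ab/q,\qquad v=-cd,\qquad A=-a-b,\qquad B=-c-d.$$
On $\mathbb K[x_1^{\pm1},\dots,x_n^{\pm1}]$, let $s_0$ send $x_1$ to $q/x_1$, let $s_n$ invert $x_n$, and let $s_i$ exchange $x_i$ and $x_{i+1}$ for $0<i<n$. Noumi's operators [Nou] are
$$T_0=u-\frac{x_1^2+Ax_1-qu}{x_1^2-q}(1-s_0),\qquad T_n=v-\frac{1+Bx_n-vx_n^2}{1-x_n^2}(1-s_n),$$
$$T_i=t-\frac{x_{i+1}-tx_i}{x_{i+1}-x_i}(1-s_i).$$
They satisfy the braid relations of type $\tilde C_n$ and $(T_i-t_i)(T_i+1)=0$, where $t_0=u$, $t_n=v$, and $t_i=t$ otherwise. Put
$$R_i=T_i+1-t_i=t_iT_i^{-1},$$
$$\mathcal Y_1=R_1\cdots R_n\cdots R_1R_0,\qquad \mathcal Y_{j+1}=R_j^{-1}\mathcal Y_jR_j^{-1}.$$
Up to scalars, the $\mathcal Y_j$ are the inverses of the operators $Y_j$ of [CGR].

By [Sah], the *nonsymmetric Koornwinder polynomials* $E_\mu$, $\mu\in\mathbb Z^n$, form a joint eigenbasis. The eigenvalue of $\mathcal Y_j$ on $E_\mu$ is $q^{\mu_j}$ times a Laurent monomial in $t$ and $uv$. The coefficient of $x^\mu$ in $E_\mu$ is 1.

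Let $W$ be the group of signed permutations. For $z\in W$, the *relative polynomial* $E^z_\mu$ is the multiple of $T_zE_\mu$ in which $x^{z\mu}$ has coefficient 1.

Let $\lambda=(\lambda_1\ge\dots\ge\lambda_n\ge0)$, with conjugate partition $\lambda'$. On words, $s_0$ and $s_n$ negate the first and last letter, and $s_i$ exchanges letters $i$ and $i+1$. The *open ASEP polynomials* $F_\mu$, $\mu\in W\lambda$, are defined by
$$\begin{aligned}
T_iF_\mu&=F_{s_i\mu}&&(\mu_i>\mu_{i+1}),&\quad T_iF_\mu&=tF_\mu&&(\mu_i=\mu_{i+1}),\\
T_nF_\mu&=F_{s_n\mu}&&(\mu_n>0),& T_nF_\mu&=vF_\mu&&(\mu_n=0),\\
T_0F_\mu&=q^{\mu_1}F_{s_0\mu}&&(\mu_1<0),& T_0F_\mu&=uF_\mu&&(\mu_1=0),
\end{aligned}\tag{1}$$
and the condition that $x^\lambda$ has coefficient 1 in $F_\lambda$. Uniqueness is reproved in §6. The symmetric Koornwinder polynomial is $K_\lambda=\sum_{\mu\in W\lambda}F_\mu$ [CGdGW].

### 2.2 Rows

A *row of size $k$* is a pair $(\eta,\sigma)$ of vectors in $\{0,\pm1\}^n$ having the same $k$-element support. Form a word $w(\eta,\sigma)$ by reading the sites from left to right and writing

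- $O$ if $\eta_i=0$,
- $P$ if $(\eta_i,\sigma_i)=(+,-)$,
- $M$ if $(\eta_i,\sigma_i)=(-,+)$,
- nothing if $\eta_i=\sigma_i\neq0$.

Fix a *level* $m\ge0$ and put $u_m=q^{2m+1}u$, $A_m=q^mA$. Suppose a word has $\ell\ge1$ letters from $\{P,M\}$ and $e$ letters $O$. Send its leftmost letter other than $O$ on one circuit, with $M$ moving right and $P$ moving left.

- Passing a letter equal to its current name has weight 1. Passing any other letter has weight $t$.
- At the right end, $M$ turns into $P$ with weight $v$. At the left end, $P$ turns into $M$ with weight $u_m$.

In place of one move of the circuit, the letter must be deleted. It is deleted alone at the right end (weight $B$), alone at the left end (weight $A_m$), or together with the opposite letter of $\{P,M\}$ that it is about to pass (weight $1-t$). Divide the resulting weight by $1-u_mvt^{\ell-1+2e}$.

Repeat until only $O$'s remain. The sequence of choices is a *reduction*, and its weight is the product of all the factors. Let $\langle w\rangle_m$ be the total weight of the reductions of $w$.

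### 2.3 Carriers

Let $\nu\in\mathbb Z^N$. A *position* is a pair $p=(j,\epsilon)$, where $\epsilon=+$ means heading **left** and $\epsilon=-$ means heading **right**. To start a *carrier* at $p$, lift the letter $\nu_j$ out of the word. The other sites keep their names.

For a carrier heading $\epsilon$, a letter $y$ has *value* $\epsilon y$. Let $h$ be the value of the carried letter. In one *step* the carrier passes the next site, or turns around at a wall. It either keeps its value or is *promoted*, with these weights.

| Obstacle | Keep value | Promotion |
|---|---|---|
| site of value $h'\le h$ | $1$ | not allowed |
| site of value $h'>h$ | $t$ | $1-t$; exchange letters with the site |
| right wall, $h\ge0$ | $1$ | not allowed |
| right wall, $h<0$ | $v$ | $1-v$; value becomes $-h$ |
| left wall, $h\ge0$ | $q^{-h}$ | not allowed |
| left wall, $h<0$ | $uq^{-h}$ | $1-u$; value becomes $-h$ |

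Keeping the value at a wall negates the carried letter. Every promotion strictly increases the value.

A *lap* consists of $2N$ steps and returns the carrier to its starting position. A lap without promotions changes nothing and has weight
$$\omega_h=q^{-h}\,t^{e(h)}(uv)^{[h<0]},\qquad e(h)=\sum_{i\ne j}\big([\nu_i>h]+[-\nu_i>h]\big).$$
This depends only on $h$ and on the multiset of absolute values of all $N$ letters, which is conserved.

A *route to value $g$* is a possibly empty sequence of laps, each containing a promotion, after which the value is $g$. Its weight is the product of its step weights, divided by $\omega_g-\omega_h$ for each lap, where $h$ is the value at the start of that lap. At the end of the route the carrier is discarded, leaving a word of length $N-1$.

### 2.4 Multiline queues

A *multiline queue* $Q$ of shape λ is built from the word $0^n$. For $m=0,1,\dots,\lambda_1-1$, do the following.

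1. Choose a row $(\eta,\sigma)$ of size $\lambda'_{m+1}$ and a level-$m$ reduction of $w(\eta,\sigma)$.
2. For each $j$ in the support, from left to right, start a carrier at $(j,\sigma_j)$ and choose a route to value $m$.
3. Write $(m+1)\eta_j$ in each vacated site $j$.

The final word lies in $W\lambda$ and is the *type* of $Q$. Let $\operatorname{wt}(Q)$ be the product of the weights of all reductions and routes. Let $x^Q$ be the product of $x^{(\eta+\sigma)/2}$ over the rows.

**Theorem 1.** For every λ and every $\mu\in W\lambda$,
$$F_\mu=\sum_{Q\text{ of type }\mu}\operatorname{wt}(Q)\,x^Q,\qquad K_\lambda=\sum_{Q\text{ of shape }\lambda}\operatorname{wt}(Q)\,x^Q.$$

The one-column case shows that the quantities $\langle w(\eta,\sigma)\rangle_m\,x^{(\eta+\sigma)/2}$ are exactly the monomial terms of $F_\eta(x;q^ma,q^mb,c,d)$. This is the polynomial computed by rhombic staircase tableaux in [CMW3]. So Theorem 1 stacks the rank-one polynomials: each monomial tells the carriers which way to set off.

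### 2.5 The open ASEP

The multispecies open ASEP on $W\lambda$ has the following moves.

- Adjacent letters swap at rate 1 if $\mu_i<\mu_{i+1}$, and at rate $t$ if $\mu_i>\mu_{i+1}$.
- The first letter changes sign at rate α if it is positive, and at rate γ if it is negative.
- The last letter changes sign at rate β if it is negative, and at rate δ if it is positive.

Negating all letters gives the convention of [MV]. Take $\alpha,\beta>0$ and $\gamma,\delta,t\ge0$, and specialize
$$q=1,\quad u=\frac\gamma\alpha,\quad v=\frac\delta\beta,\quad A=\frac{1-t-\alpha+\gamma}{\alpha},\quad B=\frac{1-t-\beta+\delta}{\beta}.\tag{2}$$
The bracket no longer depends on the level. Let $Z_{n,k}$ be the sum of $\langle w(\eta,\sigma)\rangle$ over all rows of size $k$.

**Theorem 2.** Assume $t\ne1$ and $\gamma\delta t^j\ne\alpha\beta$ for $0\le j\le2n-2$. Then every $Z_{n,k}$ is nonzero, and the unique stationary distribution is
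$$\pi_\lambda(\mu)=\frac{1}{\prod_{s=1}^{\lambda_1}Z_{n,\lambda'_s}}\ \sum_{Q\text{ of type }\mu}\operatorname{wt}(Q).$$
Suppose moreover that
$$t<1,\qquad 0\le\alpha-\gamma\le1-t,\qquad 0\le\beta-\delta\le1-t.\tag{P}$$
Then all weights are nonnegative, and the following procedure samples $\pi_\lambda$ exactly. Choose the rows independently, with probabilities $\langle w(\eta,\sigma)\rangle/Z_{n,k}$. At level $m$, run each carrier with the table entries as transition probabilities until its value is $m$.

The excluded parameter values follow by taking limits, since $\pi_\lambda$ is continuous in the rates. For $\gamma=\delta=0$, condition (P) says that the reservoir densities $\alpha/(1-t)$ and $1-\beta/(1-t)$ lie in $[0,1]$. It therefore meets all three phases of the model.

**The TASEP.** When $t=\gamma=\delta=0$, the carriers are deterministic. If cancelling adjacent pairs $MP$ reduces $w$ to $P^iO^eM^j$, then
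$$\langle w\rangle=(\alpha^{-1}-1)^i(\beta^{-1}-1)^j,$$
and otherwise $\langle w\rangle=0$. At $\alpha=\beta=1$ we obtain an unweighted count, as in [MV].

**Example.** Take the TASEP with $\lambda=(2,1)$. The first row produces the words $++$, $+-$, $-+$, $--$ with weights
$$(1+A)^2,\quad(1+A)(1+B),\quad2+A+B,\quad(1+B)^2.$$
For type $(-1,-2)$ the second row has $\eta=(0,-)$. If $\sigma=(0,-)$, its weight is 1 and the first word must be $-+$ or $--$. If $\sigma=(0,+)$, its weight is $B$ and the first word must be $+-$, $-+$ or $--$. The total weight is $(1+B)^2(3+A+B)$.

### 2.6 All relative polynomials

Fix $\mu\in W\lambda$ and $z\in W$. An *unloading* of a word $\nu\in W\lambda$ has stages $i=1,\dots,n$. At stage $i$:

1. Start a carrier at site $|z(i)|$, heading right if $z(i)>0$ and left otherwise.
2. Take steps, possibly none, until it is at the left end heading right.
3. Follow a route to value $-\mu_i$.

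During stage $i$, replace $q^{-h}$, both in the table and in $\omega_h$, by
$$\xi_h=q^{-h}\prod_{j<i}t^{[\mu_j>h]-[\mu_j>-h]}.$$
The weight of an unloading is the product of its step and route weights. The word $z\mu$ has exactly one unloading $U_0$. It contains no promotions, so its weight is a Laurent monomial.

**Theorem 3.** We have
$$E^z_\mu=\frac1{\operatorname{wt}(U_0)}\sum_{Q,U}\operatorname{wt}(U)\operatorname{wt}(Q)\,x^Q,$$
where $Q$ has shape λ and $U$ is an unloading of the type of $Q$. The case $z=1$ gives $E_\mu$.

## 3. The row algebra

**Lemma 4.** Extend $\langle\,\cdot\,\rangle_m$ linearly. Inside the bracket one may use the relations
$$MP=tPM+1-t,\qquad MO=tOM,\qquad OP=tPO.\tag{3}$$
Moreover,
$$\langle wM\rangle_m=\langle w(vP+B)\rangle_m,\qquad \langle Pw\rangle_m=\langle(u_mM+A_m)w\rangle_m.\tag{4}$$

*Proof.* On a space with basis $|j\rangle$, $j\ge0$, put
$$P|j\rangle=|j+1\rangle,\qquad M|j\rangle=(1-t^j)|j-1\rangle,\qquad O|j\rangle=t^j|j\rangle.$$
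These operators satisfy (3). Define $\langle L|=\sum L_j\langle j|$ and $|V\rangle=\sum V_j|j\rangle$ by $L_0=V_0=1$, $L_{-1}=V_{-1}=0$, and
$$L_{j+1}=A_mL_j+u_m(1-t^j)L_{j-1},\qquad(1-t^{j+1})V_{j+1}=BV_j+vV_{j-1}.$$
Give $A$ degree 1 and $u$ degree 2. Then $L_j$ is homogeneous of degree $j$, so $\langle L|w|V\rangle$ is a formal power series in $A$ and $u$. The series $\langle L|O^e|V\rangle$ has constant term 1.

For a word $w$ with $e$ letters $O$, put $f(w)=\langle L|w|V\rangle/\langle L|O^e|V\rangle$. Then $f$ satisfies (3) and (4), and $f(O^e)=1$.

Use these relations to move the leftmost letter other than $O$ through one circuit. The word $w$ reappears with coefficient $u_mvt^{\ell-1+2e}$. The remaining terms are the deletions of §2.2, with their weights. Solving for $f(w)$ and inducting on $\ell$ gives $f(w)=\langle w\rangle_m$. ∎

## 4. Carriers and the Hecke algebra

Let $\mathcal V$ be the $\mathbb K$-span of the signed permutations of a word of length $N$. For §6 we allow $q^{-y}$ to be replaced by any $\xi_y\in q^{-y}t^{\mathbb Z}$ with $\xi_{-y}=\xi_y^{-1}$.

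Define $\rho_i$ for $0<i<N$, acting on letters $i$ and $i+1$, and $\rho_N,\rho_0$, acting on the last and first letters:
$$\rho_i(y,y')=\begin{cases}(y',y)&y\le y',\\ t\,(y',y)+(1-t)(y,y')&y>y',\end{cases}$$
$$\rho_N(y)=\begin{cases}(-y)&y\le0,\\ v\,(-y)+(1-v)(y)&y>0,\end{cases}\qquad
\rho_0(y)=\begin{cases}\xi_y\,(-y)&y\ge0,\\ u\xi_y\,(-y)+(1-u)(y)&y<0.\end{cases}$$

These operators are invertible and satisfy the braid relations of type $\tilde C_N$. Indeed, $\rho_1,\dots,\rho_N$ are the transposes of the matrices of $t_iT_i^{-1}$ on the standard permutation module of the finite Hecke algebra of type B. The family $\rho_0,\dots,\rho_{N-1}$ is the mirror image of such a family, conjugated by the diagonal matrix with entries $\prod_{\nu_i>0}\xi_{\nu_i}$. Finally, $\rho_0$ and $\rho_N$ commute when $N\ge2$.

For $N=n$ and $\xi_y=q^{-y}$, comparing coefficients shows that (1) is equivalent to
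$$R_i\Psi=\rho_i\Psi\quad(0\le i\le n),\qquad\text{where }\Psi=\sum_\mu F_\mu\otimes\mu.\tag{5}$$
Here $R_i$ acts on polynomials and $\rho_i$ acts on words.

Record the state of a carrier by reinserting its letter at its current location. The table in §2.3 then says that the step from $(j,-)$ is $\rho_j$ and the step from $(j,+)$ is $\rho_{j-1}$.

Let $\Omega_p$ be the operator of a lap from $p=(j,\epsilon)$. It is the product, in one order or the other, of
$$\rho_{j-1}\cdots\rho_1\rho_0\rho_1\cdots\rho_{j-1}\quad\text{and}\quad\rho_j\cdots\rho_N\cdots\rho_j.$$
We need two facts.

- If a step $\rho_i$ leads from $p$ to $p'$, then $\Omega_{p'}\rho_i=\rho_i\Omega_p$.
- If $\rho_i$ does not touch site $j$, it commutes with $\Omega_p$.

The first is immediate. For the second, by symmetry take $i\le j-2$. Then $\rho_i$ commutes with every factor of the second product. For $i\ge1$ it commutes with the first product by the relation $\rho_i(\rho_{j-1}\cdots\rho_1)=(\rho_{j-1}\cdots\rho_1)\rho_{i+1}$ and its reverse. For $i=0$, use the fact that $\rho_0$ commutes with $\rho_1\rho_0\rho_1$.

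Let $\Phi^g_p\nu$ be the weighted sum of the words left by all routes from $(\nu,p)$ to value $g$. If $\nu$ has value $g$ at $p$, this map simply deletes the letter. If the value exceeds $g$, it gives 0. Write $o=(1,-)$.

**Lemma 5.**

(a) We have $\Phi_p^g\Omega_p=\omega_g\Phi_p^g$. Any linear map Θ on $\mathcal V$ with $\Theta\Omega_p=\omega_g\Theta$ is determined by its restriction to the words of value $g$ at $p$.

(b) If $\rho_i$ does not touch the site of $p$, then $\Phi^g_p\rho_i=\rho_i\Phi_p^g$. On the right, $\rho_i$ acts on the same sites of the shortened word.

(c) For $N\ge2$, we have $\Phi_o^g\,\rho_1^{-1}\Omega_o\rho_1^{-1}=\Omega'_o\,\Phi_o^g$. Here $\Omega_o'$ is the lap from the left end of the shortened word, with $\xi_y$ replaced by $\xi'_y=\xi_y\,t^{[-y>g]-[y>g]}$.

*Proof.* (a) If $\nu$ has value $h$, write $\Omega_p\nu=\omega_h\nu+S\nu$. Here $S$ collects the laps containing a promotion, so it strictly raises the value. The equation $\Theta\Omega_p=\omega_g\Theta$ reads
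$$(\omega_g-\omega_h)\,\Theta\nu=\Theta S\nu.$$
For $\Theta=\Phi_p^g$ and $h<g$, this is the decomposition of a route by its first lap. For $h\ge g$ both sides vanish. Since $\omega_h\ne\omega_g$ when $h\ne g$, uniqueness follows by descending induction on $h$.

(b) Both sides satisfy the equation in (a), and they agree on words of value $g$.

(c) Put $\tau=\rho_1^{-1}\rho_0\rho_1$. It commutes with $\Omega_o$, because $\rho_0$ commutes with $\Omega_{(2,-)}$.

The operator $\rho_1$ maps the span of the words of value greater than $g$ at $o$ bijectively onto the corresponding span at $(2,-)$. Modulo these spans,
$$\rho_1(-g,y,\dots)=t^{[-y>g]}(y,-g,\dots).$$
So on words of value $g$, modulo higher values, τ acts on the second letter as $\rho_0$ does, except that the term $y\mapsto-y$ gains the factor $t^{[-y>g]-[y>g]}$.

By (a), $\Phi_o^g\tau=\rho_0'\Phi_o^g$, where $\rho'_0$ uses $\xi'$. Now apply (b) to the factorization $\rho_1^{-1}\Omega_o\rho_1^{-1}=\tau\rho_2\cdots\rho_N\cdots\rho_2$. ∎

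For the rest of this section take $\xi_y=q^{-y}$. Suppose that all letters lie in $[-m,m]$ and that at least $k$ of them have absolute value $m$. Write $\Phi_p=\Phi_p^m$, and note that $\omega_m=q^{-m}$. Put $\bar\rho_0=q^m\rho_0$, and $\bar\rho_i=\rho_i$ for $i>0$.

Let $\sigma\in\{0,\pm1\}^N$ have $k$ nonzero entries. Let $\Phi_\sigma$ be the result of running the carriers $(j,\sigma_j)$ to value $m$, one after another. Call $i$ *active* if $\rho_i$ is the next step of one of these carriers, that is, if $\sigma_i=-1$ or $\sigma_{i+1}=+1$.

**Lemma 6.** The map $\Phi_\sigma$ does not depend on the order of the carriers. If $i$ is active, then
$$\Phi_\sigma=\Phi_{s_i\sigma}\,\bar\rho_i.\tag{6}$$
If $\rho_i$ touches no site in the support of σ, then $\Phi_\sigma\rho_i=\rho_i\Phi_\sigma$.

*Proof.* The last assertion follows from Lemma 5(b).

*One carrier.* Both sides of (6) satisfy the equation of Lemma 5(a). They agree on words of value $m$, because a carrier of value $m$ makes every $\bar\rho$-step with weight 1 and leaves the other letters unchanged.

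*Two carriers.* Let $\Delta_\sigma$ be the difference between the two orders. We claim that $\Delta_\sigma=\pm\Delta_{s_i\sigma}\bar\rho_i$ whenever $i$ is active and $s_i\sigma\ne\sigma$.

If a carrier turns at a wall or passes a site outside the support, this follows from the one-carrier case and Lemma 5(b). If the two carriers are adjacent and face each other, apply the one-carrier case to whichever runs first. The other occupies the same place in the shortened word before and after this step. This proves the claim.

These moves and their inverses connect all σ with two nonzero entries. It therefore suffices to treat $\sigma=(-,-,0,\dots,0)$.

Let $\Theta=\Phi_o\Phi_o$, where each factor starts at the left end of the current word. The two orders give Θ and $\Theta\rho_1^{-1}$. Put $\bar\Omega=q^m\Omega_o$. When $g=m$ we have $\xi'=\xi$, so Lemma 5(a) and (c) give
$$\Theta\bar\Omega=\Theta,\qquad\Theta\rho_1^{-1}\bar\Omega=\Theta\rho_1.$$
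The quadratic relation for $\rho_1$ is $\rho_1-1=t(\rho_1^{-1}-1)$. Hence $\Delta=\Theta(\rho_1^{-1}-1)$ satisfies
$$\Delta\bar\Omega=t\Delta.$$
Every eigenvalue $q^m\omega_h$ of $\bar\Omega$ either equals 1 or contains a positive power of $q$. None equals $t$, so $\Delta=0$.

*Any number of carriers.* Order independence follows by exchanging consecutive carriers. To obtain (6), run first a carrier whose next step is $\rho_i$, and apply the one-carrier case. ∎

## 5. Proof of Theorem 1

Put $\Psi=\sum_Q\operatorname{wt}(Q)\,x^Q\otimes\operatorname{type}(Q)$. We prove three statements by induction on $\lambda_1$.

1. Ψ satisfies (5).
2. All exponents in Ψ have absolute value at most $\lambda_1$.
3. For $\nu\in W\lambda$, the coefficient of $x^\nu$ in Ψ is the word ν.

These imply Theorem 1. They are clear for $\lambda=0$.

Let $\lambda_1=m+1$ and $k=\lambda'_{m+1}$. Let $\lambda^-$ be λ with its last column removed, and let $\Psi^-$ be its generating vector.

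Encode $\mu\in W\lambda$ as $(\eta,\kappa)$. Here η records the sites and signs of the letters $\pm(m+1)$, and κ is the word formed by the other letters. Let $\Psi_\eta$ be the part of Ψ with given η, viewed as a combination of words κ. By the definition of a multiline queue,
$$\Psi_\eta=\sum_\sigma x^{(\eta+\sigma)/2}\,\langle w(\eta,\sigma)\rangle_m\,\phi_\sigma,\qquad\phi_\sigma=\Phi_\sigma\Psi^-.\tag{7}$$

**Relations for φ.** Combine (6) with (5) for $\Psi^-$. For $0<i<n$, if $\sigma_i\le\sigma_{i+1}$ and these are not both zero, then
$$R_i\phi_{s_i\sigma}=\phi_\sigma,\qquad T_i\phi_\sigma=t\,\phi_{s_i\sigma}.\tag{8}$$
At the walls, displaying only the end entry of σ,
$$R_n\phi_+=\phi_-,\quad T_n\phi_-=v\phi_+,\qquad R_0\phi_-=q^{-m}\phi_+,\quad T_0\phi_+=q^mu\,\phi_-.\tag{9}$$

**Operator identities.** Write $\bar x=x^{-1}$. For a Laurent polynomial $f$, the operator $T_i\circ f-(s_if)\,T_i$ is multiplication by $T_i(f)-t_i\,s_if$. This gives
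$$T_ix_i=x_{i+1}R_i,\qquad T_i\bar x_{i+1}=\bar x_iR_i,\qquad T_ix_i\bar x_{i+1}=\bar x_ix_{i+1}R_i+1-t,$$
$$T_nx_n=\bar x_nR_n+B,\qquad T_0\bar x_1=q^{-1}(x_1R_0+A).$$

**Sites outside the support.** Suppose η vanishes at every site touched by $\rho_i$. Then $R_i$ commutes with the monomials in (7). By Lemma 6,
$$R_i\phi_\sigma=\Phi_\sigma\rho_i\Psi^-=\rho_i\phi_\sigma.$$
So (5) holds on these components.

In every other case $s_i\mu=(s_i\eta,\kappa)$, and the conditions in (1) can be read from η. Fix σ away from the sites concerned and suppress the other sites. The letters $P,M,O$ below are understood to sit inside the bracket.

**The bulk.** Write $T,x,y$ for $T_i,x_i,x_{i+1}$. Using (3) and (8),
$$T\Psi_{+0}=T(xO\phi_{+0}+PO\phi_{-0})=yO\phi_{0+}+tPO\phi_{0-}=\Psi_{0+},$$
$$T\Psi_{0-}=T(\bar yO\phi_{0-}+OM\phi_{0+})=\bar xO\phi_{-0}+tOM\phi_{+0}=\Psi_{-0},$$
and
$$\begin{aligned}T\Psi_{+-}&=T\big(x\bar y\phi_{+-}+xM\phi_{++}+\bar yP\phi_{--}+PM\phi_{-+}\big)\\&=\bar xy\phi_{-+}+yM\phi_{++}+\bar xP\phi_{--}+(tPM+1-t)\phi_{+-}\\&=\Psi_{-+}.\end{aligned}$$
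For equal signs,
$$\Psi_{++}=xy\phi_{++}+P(1+T)(x\phi_{+-})+PP\phi_{--},$$
$$\Psi_{--}=\bar x\bar y\phi_{--}+M(1+T)(\bar y\phi_{+-})+MM\phi_{++}.$$
The operator $T-t$ kills the outer terms by (8), since it commutes with $xy$. It kills the middle terms because $(T-t)(T+1)=0$.

**The walls.** Using (4) and (9),
$$T_n\Psi_+=T_n(x_n\phi_++P\phi_-)=\bar x_n\phi_-+(B+vP)\phi_+=\Psi_-,$$
$$T_0\Psi_-=T_0(\bar x_1\phi_-+M\phi_+)=q^{-m-1}\big(x_1\phi_++(A_m+u_mM)\phi_-\big)=q^{-m-1}\Psi_+.$$
This verifies every case of (1).

**Normalization.** Statement 2 is immediate from (7). For statement 3, let $\nu=(\eta',\kappa')$. All exponents of $\Psi^-$ lie in $[-m,m]$. So a term of (7) can contain $x^\nu$ only if $\eta=\sigma=\eta'$.

By induction, the coefficient of $x^{\nu-\eta'}$ in $\Psi^-$ is the word $\nu-\eta'$. In that word every carrier of $\eta'$ already has value $m$, so $\Phi_{\eta'}(\nu-\eta')=\kappa'$. Thus the coefficient of $x^\nu$ in Ψ is ν. ∎

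## 6. Proof of Theorem 3

Let Ψ be any solution of (5). Put $\Omega_1=\Omega_o$ and $\Omega_{j+1}=\rho_j^{-1}\Omega_j\rho_j^{-1}$. Operators on polynomials commute with operators on words, so (5) turns a product of $R$'s into the reversed product of ρ's. Hence $\mathcal Y_j\Psi=\Omega_j\Psi$.

Define the linear functional
$$\Theta_\mu=\Phi_o^{-\mu_n}\cdots\Phi_o^{-\mu_1}.$$
Each factor starts at the left end of the current word, and ξ is updated after each factor as in Lemma 5(c). These updates are those of §2.6.

By Lemma 5(b) and (c), each factor intertwines $\Omega_{j+1}$ with the operator $\Omega_j$ of the shortened word. Lemma 5(a) then gives $\Theta_\mu\Omega_j=\zeta_j\Theta_\mu$, where $\zeta_j$ is $q^{\mu_j}$ times a Laurent monomial in $t$ and $uv$. Comparing powers of $q$ with the eigenvalues in §2.1 shows that $\Theta_\mu\Psi$ is a scalar multiple of $E_\mu$.

For $\mu=\lambda$, each target is the least possible value, so $\Theta_\lambda$ extracts the component of the word λ. Thus every normalized solution of (1) has $F_\lambda=E_\lambda$. Equations (1) then determine the other $F_\mu$, which proves the uniqueness asserted in §2.1.

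Now take the Ψ of §5. Since $\Theta_\mu(\mu)=1$, statement 3 there gives $\Theta_\mu\Psi=E_\mu$.

For a reduced word $z=s_{i_1}\cdots s_{i_\ell}$, put $\rho_z=\rho_{i_1}\cdots\rho_{i_\ell}$. By (5), $T_zE_\mu$ is a nonzero multiple of $\Theta_\mu\rho_z^{-1}\Psi$.

Factor $z=z_1z'$ with lengths adding, where $z'\in\langle s_2,\dots,s_n\rangle$ and
$$z_1=\begin{cases}s_{j-1}\cdots s_1&\text{if }z(1)=j,\\ s_j\cdots s_n\cdots s_1&\text{if }z(1)=-j.\end{cases}$$
Then $\rho_{z_1}$ is the product of the steps from $o$ to the starting position $p$ of stage 1. Let Γ be the product of the steps from $p$ onward to $o$.

Since $\Gamma\rho_{z_1}$ is either 1 or $\Omega_o$, Lemma 5(a) shows that $\Phi_o^{-\mu_1}\rho_{z_1}^{-1}$ is a nonzero multiple of $\Phi_o^{-\mu_1}\Gamma$. The latter operator is stage 1 of an unloading. By Lemma 5(b), $\rho_{z'}^{-1}$ passes through $\Phi_o^{-\mu_1}$ to the shortened word, and we repeat the argument there.

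Thus $T_zE_\mu$ is a nonzero multiple of $\sum_{Q,U}\operatorname{wt}(U)\operatorname{wt}(Q)\,x^Q$. By statement 3 of §5, the coefficient of $x^{z\mu}$ in this sum is $\operatorname{wt}(U_0)$. ∎

## 7. Proof of Theorem 2

**Specialization.** At $q=1$, each denominator of a queue weight has one of two forms: $1-uvt^j$ with $0\le j\le2n-2$, or $1-t^{e(h)}$ with $0\le h<m$. In the second case $e(h)\ge1$, because the word still contains a letter $\pm m$. The hypotheses make all these denominators nonzero, so (5) specializes under (2).

**Stationarity.** The generator, acting on measures, is
$$\mathcal L=\alpha(\rho_0-1)+\sum_{i=1}^{n-1}(\rho_i-1)+\beta(\rho_n-1).$$
We use the standard telescoping argument (see [CGdGW]). By (2),
$$1+A-u=\frac{1-t}\alpha,\qquad1+B-v=\frac{1-t}\beta.$$
Write $\partial_i=\partial/\partial x_i$. For any Laurent polynomial $f$, at the point $\mathbf 1=(1,\dots,1)$ we have
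$$\alpha(R_0-1)f=-(1-t)\partial_1f,\qquad\beta(R_n-1)f=(1-t)\partial_nf,$$
$$(R_i-1)f=(1-t)(\partial_i-\partial_{i+1})f.$$
These sum to zero. Hence (5) gives $\mathcal L\Psi(\mathbf 1)=0$.

Every state leads to λ: sort the word using swaps of rate 1, change the sign of the last letter if it is negative, and repeat. So the stationary distribution is unique and spans $\ker\mathcal L$.

**Total mass.** Let Σ be the functional that sums the coefficients of words. At $q=1$ we have $\Sigma\rho_i=\Sigma$. The uniqueness in Lemma 5(a) still applies, because $\omega_h\ne1=\omega_m$ for $h<m$. It gives $\Sigma\Phi_p=\Sigma$. Summing (7) over η therefore yields
$$\Sigma\Psi(\mathbf 1)=\prod_sZ_{n,\lambda'_s}.$$

It remains to see that $Z_{n,k}\ne0$. For a single column of height $k$, the components of $\Psi(\mathbf 1)$ are $\langle X_{\eta_1}\cdots X_{\eta_n}\rangle$, where $X_+=1+P$, $X_-=1+M$ and $X_0=O$. By (4),
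$$\big\langle O^{n-k}(X_--vX_+)^k\big\rangle=\Big(\frac{1-t}{\beta}\Big)^k\ne0.$$
So $\Psi(\mathbf 1)$ is a nonzero multiple of a probability vector, and its total mass $Z_{n,k}$ is nonzero. This proves the formula for $\pi_\lambda$.

**Sampling.** Under (P) we have $A,B\ge0$ and $0\le u,v\le1$. Also $uv<1$, since $\gamma\delta\ne\alpha\beta$. So all weights are nonnegative, and each line of the table is a probability distribution.

For $h<m$ we have $\omega_h<1$, so a carrier reaches value $m$ almost surely. The factor $1/(1-\omega_h)$ in a route sums over any number of laps without promotion. Once the value is $m$, the rest of the lap changes no site. Hence $\Phi_p$ is exactly the Markov kernel of the random carrier, and (7) gives the stated procedure. ∎
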